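\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{facts}{Facts}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\CP}{\mathcal P}
\newcommand{\CB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\CG}{\mathcal G}
\newcommand{\CM}{\mathcal M}
\newcommand{\CT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Quadratic pressure and stable uniqueness]{Quadratic pressure, stable uniqueness and exponential decay of correlations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider any finite-range interaction on $\Z^d$ with a finite alphabet. We prove that if all absolutely summable interactions near it have a unique equilibrium state, then its own equilibrium state has exponentially decaying correlations and a spectral gap, and the pressure is $C^\infty$ along finite-range families. No monotonicity, symmetry or small parameter is assumed. Hence every critical point, every massless phase and every transition of finite order is a limit of first-order transitions. The distance to phase coexistence is at most a constant divided by the correlation length. The proof goes through the quadratic pressure of generalized Curie--Weiss models. In the other direction, we show that the hypothesis holds throughout the Dobrushin--Shlosman region.
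\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

The words \emph{phase transition} are used for at least three things: the coexistence of several equilibrium states, a singularity of the pressure, and an infinite correlation length. Along a fixed one-parameter family these notions differ. The planar Ising model at its critical temperature has only one equilibrium state. For continuous potentials in dimension one, the pressure can be analytic while several states coexist \cite{Lep}, and it can be an almost arbitrary convex function \cite{KQ}.

Leplaideur and Watbled \cite{LW} set out to compare these notions in Ergodic Theory and in Statistical Mechanics, with a view to $\Z^d$-actions. They introduced the \emph{quadratic pressure}, which is the pressure of a Curie--Weiss model built on an arbitrary observable. They expected its singularities to go together with bifurcations of the equilibrium states. Their formalism was developed further in \cite{BKL,BPL}.

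We study the corresponding question for ordinary lattice systems. In familiar phase diagrams, critical points lie on the boundary of a coexistence region. Is this a general law? In other words, \emph{if uniqueness of the equilibrium state survives all small perturbations, must the system be regular in the other senses too?}

To our knowledge, the existing results are of three kinds.
\begin{itemize}
\item Sharpness theorems give exponential decay below the critical coupling for ferromagnetic Ising and Potts models \cite{ABF,DRT}. They rely on correlation inequalities or monotonicity.
\item Dobrushin and Shlosman \cite{DS} showed that many forms of analyticity and of decay of correlations are equivalent. Their conditions are quantitative, and uniform over volumes and boundary conditions.
\item Israel \cite{Is75,Is} produced coexistence by summable long-range perturbations, using the Bishop--Phelps theorem; see also \cite{DvE,So}. The perturbation is small when one starts from long-range order, or from a local observable with large susceptibility. This does not cover a massless system in which all susceptibilities are finite.
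\end{itemize}

Our main result (Theorem \ref{thm-main}) answers the question for all finite-range interactions, in all dimensions: stable uniqueness forces exponential decay of correlations. It also forces smoothness of the pressure (Theorem \ref{thm-smooth}).

The link is the quadratic pressure. Israel's method shows that stable uniqueness prevents the generalized Curie--Weiss models from ordering at weak coupling. The new step (Theorem \ref{thm-quad}) is that this mean-field property implies a spectral gap. Its idea is the following. A slow mode can be excited at a small cost in free energy. Because it is slow, it can be read from the spins of a sparse grid. A Curie--Weiss interaction built on these few spins then orders at too weak a coupling.

\subsection{Setting and statements}

\subsubsection{Thermodynamic formalism on $\Z^d$}

Let $\Lambda$ be a finite alphabet, $d\ge1$ and $\Sigma=\Lambda^{\Z^d}$, with shifts $(\sigma^x\omega)_y=\omega_{x+y}$. We write $\tau_xf=f\circ\sigma^x$ and $\nu(f)=\int f\,d\nu$. Distances in $\Z^d$ are taken in the sup norm, and $B_L=\{0,\dots,L-1\}^d$. A function is \emph{supported in} $X\subset\Z^d$ if it depends only on the spins in $X$. It is \emph{local} if $X$ can be taken finite.

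An \emph{interaction} is a family $\Phi=(\Phi_X)$ of real functions, indexed by the nonempty finite subsets of $\Z^d$, such that $\Phi_X$ is supported in $X$ and $\Phi_{X+x}=\tau_x\Phi_X$. We work in the usual Banach space $\CB$ of absolutely summable interactions, with norm
$$\|\Phi\|=\sum_{X\ni0}\|\Phi_X\|_\infty .$$
The interaction has \emph{range} $R$, an integer $\ge1$, if $\Phi_X=0$ whenever $X$ has diameter larger than $R$. The translates of a local function $\psi$ supported in $X$ form an interaction $[\psi]$ of norm $|X|\,\|\psi\|_\infty$.

The inverse temperature and the sign of the energy are absorbed in $\Phi$. With $\varphi_\Phi=\sum_{X\ni0}\Phi_X/|X|$, the \emph{pressure} is
$$\CP(\Phi)=\max_\nu\{h_\nu+\nu(\varphi_\Phi)\}.$$
Here $\nu$ runs over the shift-invariant probabilities and $h_\nu$ is the entropy per site. The maximizers are the \emph{equilibrium states}. We denote the deficit of $\nu$ by
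$$D(\nu)=\CP(\Phi)-h_\nu-\nu(\varphi_\Phi)\ge0 .$$
It is an affine function of $\nu$. For finite $W$, the Gibbs kernel is
$$\gamma_Wf(\eta)=\gamma_W(f|\eta)=\frac1{Z_W(\eta)}\sum_{\omega=\eta\text{ off }W}f(\omega)\exp\sum_{X\cap W\ne\emptyset}\Phi_X(\omega),$$
where $Z_W(\eta)$ is the normalization. A \emph{Gibbs measure} is a probability preserved by all these kernels. We use the following classical results (see \cite{Ge,Is}).

\begin{facts}
\emph{(a)} The pressure is convex and continuous on $\CB$, and it is the limit of the finite-volume pressures for any boundary condition. For finite range, $\log Z_{B_L}(\eta)=L^d\CP(\Phi)+O(L^{d-1})$ uniformly in $\eta$.

\emph{(b)} The equilibrium state is unique if and only if $t\mapsto\CP(\Phi+t[\psi])$ is differentiable at $0$ for every local $\psi$. In that case it is ergodic, and the derivative is the integral of $\psi$.

\emph{(c)} An invariant probability is an equilibrium state if and only if it is a Gibbs measure. The same holds for periodic interactions and periodic probabilities.

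\emph{(d)} An invariant probability which is trivial on the tail $\sigma$-algebra $\CT$ is mixing.
\end{facts}

\subsubsection{Stable uniqueness}

Let $\CC\subset\CB$ be the \emph{coexistence set}, that is, the set of interactions with more than one equilibrium state. By Fact (b), these are the points of first-order transition. We set
$$\delta(\Phi)=\dist(\Phi,\CC),$$
and say that $\Phi$ has \emph{stable uniqueness} if $\delta(\Phi)>0$.

\begin{theorem}\label{thm-main}\emph{\textbf{Stable uniqueness implies exponential decay}}

Let $\Phi$ have range $R$, and assume $\delta(\Phi)\ge\eps$ with $0<\eps\le1$. Let $\mu$ be its equilibrium state and $n=\lceil2^{12}dR/\eps\rceil$.
\begin{enumerate}
\item If $f,g\in L^2(\mu)$ are supported in two sets, finite or not, at distance $r$ from each other, then
$$|\Cov_\mu(f,g)|\le2^{-\lfloor r/n\rfloor}\sqrt{\Var_\mu f\,\Var_\mu g}.$$
\item The Glauber dynamics has a spectral gap: there is $C$ such that every local $f$ satisfies
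$$\Var_\mu f\le C\sum_{x\in\Z^d}\mu\big(|f-\gamma_{\{x\}}f|^2\big).$$
\end{enumerate}
\end{theorem}

The bound in (1) does not involve the sizes of the two sets. Let $\xi$ be the correlation length, that is, the inverse of the slowest exponential rate of decay of correlations between local functions. Then (1) gives
\begin{equation}\label{eq-xi}
\min\{1,\delta(\Phi)\}\le\frac{2^{13}\,dR}{\xi}.
\end{equation}
The constant depends neither on the alphabet nor on the strength of $\Phi$.

\subsubsection{The quadratic pressure}

Let $\mu$ be an equilibrium state for $\Phi$ and let $\psi$ be local. Following \cite{LW}, we add to $\Phi$ a Curie--Weiss interaction built on the centred observable $\psi-\mu(\psi)$. Its quadratic pressure is
$$\CP_2(\beta,\psi)=\max_\nu\Big\{h_\nu+\nu(\varphi_\Phi)+\frac\beta2\big(\nu(\psi)-\mu(\psi)\big)^2\Big\},\qquad\beta\ge0 .$$
The measure $\mu$ remains a maximizer up to the critical value
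$$\beta_c(\psi)=\sup\{\beta\ge0:\ \CP_2(\beta,\psi)=\CP(\Phi)\}=\inf_{\nu(\psi)\ne\mu(\psi)}\frac{2D(\nu)}{(\nu(\psi)-\mu(\psi))^2}.$$

\begin{theorem}\label{thm-quad}\emph{\textbf{Mean-field critical points bound the correlation length}}

Let $\Phi$ have range $R$ and let $\mu$ be an equilibrium state. Assume that there is $0<\kappa\le1$ such that
$$\beta_c(\psi)\ge\frac{\kappa}{|X|}$$
for every nonempty finite $X$ and every $\psi:\Sigma\to[0,1]$ supported in $X$. Then both conclusions of Theorem \ref{thm-main} hold, with $n=\lceil2^9dR/\kappa\rceil$.
\end{theorem}

\subsubsection{Comparing the notions of phase transition}

The next result deals with singularities of the pressure.

\begin{theorem}\label{thm-smooth}\emph{\textbf{Smoothness away from coexistence}}

Let $\Phi^0,\dots,\Phi^q$ have finite range, and set $\Phi(t)=\Phi^0+\sum_{i=1}^qt_i\Phi^i$. On the open set $\{t\in\R^q:\delta(\Phi(t))>0\}$, the pressure and the equilibrium expectations of all local functions are $C^\infty$ functions of $t$.
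\end{theorem}

Theorems \ref{thm-main} and \ref{thm-smooth} would be empty if $\CC$ were dense. This has to be ruled out, since large spaces of interactions have many pathologies \cite{Is,vEFS}.

\begin{theorem}\label{thm-conv}\emph{\textbf{A converse}}

Let $\Phi$ have finite range. Assume that there is $C_0$ such that every measure $\pi=\gamma_W(\cdot|\eta)$, with $W$ finite and $\eta\in\Sigma$, satisfies
\begin{equation}\label{eq-unifgap}
\Var_\pi f\le C_0\sum_{x\in W}\pi\big(|f-\gamma_{\{x\}}f|^2\big)\quad\text{for all }f.
\end{equation}
Then $\delta(\Phi)>0$.
\end{theorem}

Condition \eqref{eq-unifgap} is equivalent to the complete analyticity, or strong spatial mixing, of Dobrushin and Shlosman \cite{DS,SZ}. In particular it holds at high temperature. So stable uniqueness lies between a spectral gap in all finite volumes and a spectral gap in infinite volume.

\subsubsection{Consequences and remaining questions}\leavevmode

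$\bullet$ A finite-range interaction belongs to the closure of $\CC$ as soon as one of its correlation functions fails to decay exponentially, or its pressure fails to be $C^\infty$ near it along some finite-range family. This applies at every point of a massless phase, and not only on its boundary.

$\bullet$ The proof shows where coexistence is found. It is produced by a perturbation $J_*[\psi]+\sum_xJ_x[\psi\,\tau_x\psi]$, with a single local $\psi$ and summable $J$. This is a generalized Curie--Weiss interaction with decaying couplings. In general its range is infinite.

$\bullet$ The nearest-neighbour Ising ferromagnet in zero field has strong spatial mixing at all temperatures above the critical one \cite{DSS}. For this model, stable uniqueness therefore holds exactly in the high-temperature phase.

$\bullet$ We do not prove that the pressure in Theorem \ref{thm-smooth} is analytic. Nor do we determine the exact place of stable uniqueness between the two spectral gap conditions.

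\subsection{Plan of the paper}

Section \ref{sec-quad} contains the proof of Theorem \ref{thm-quad}, which is the core of the argument. Theorem \ref{thm-main} is deduced from it in Section \ref{sec-main}, and Theorem \ref{thm-smooth} in Section \ref{sec-smooth}. Section \ref{sec-conv} proves Theorem \ref{thm-conv} and is independent of the others.

\section{Proof of Theorem \ref{thm-quad}}\label{sec-quad}

The hypothesis says that
\begin{equation}\label{eq-Q}
\kappa\,\big(\nu(\psi)-\mu(\psi)\big)^2\le2|X|\,D(\nu)
\end{equation}
for every invariant $\nu$ and every $\psi:\Sigma\to[0,1]$ supported in $X$. Taking $D(\nu)=0$, we see that $\mu$ is the only equilibrium state.

\subsection{Triviality of the tail}

\begin{lemma}\label{lem-tail}
The measure $\mu$ is trivial on $\CT$. In particular it is mixing.
\end{lemma}

\begin{proof}
Tile $\Z^d$ by the cubes $B_L+Lz$, $z\in\Z^d$. Given boundary conditions $(\eta^z)_{z\in\Z^d}$, fill the tiles independently, tile $z$ receiving a translated sample of $\gamma_{B_L}(\cdot|\eta^z)$. Then apply a uniform shift in $B_L$. We use two choices of the $\eta^z$. If they are independent with law $\mu$, we call the resulting invariant measure $\nu_1$. If they are all equal to a single sample of $\mu$, we call it $\nu_2$.

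The entropy of $\gamma_{B_L}(\cdot|\eta)$ plus its expectation of $\sum_{X\cap B_L\neq\emptyset}\Phi_X$ equals $\log Z_{B_L}(\eta)$. The terms of $\Phi$ which cross the boundary of a tile contribute $O(L^{d-1})$. Fact (a) and concavity of entropy therefore give $D(\nu_1)=O(1/L)$ and $D(\nu_2)=O(1/L)$.

Let $f$ be real and local, with $|f|\le1$ and $\mu(f)=0$. Put $g=f\cdot\tau_{(L,0,\dots,0)}f$. Except for a proportion $O(1/L)$ of the shifts, the two factors of $g$ are supported at the same position in two different tiles. Hence $\nu_1(g)=O(1/L)$, whereas
$$\nu_2(g)=L^{-d}\sum_{x\in B_L}\mu\big((\gamma_{B_L}\tau_xf)^2\big)+O(1/L)\ \ge\ \mu\big(\mu(f|\CT)^2\big)+O(1/L).$$
The support of $g$ has bounded cardinality. By \eqref{eq-Q} applied to $(1+g)/2$, both $\nu_1(g)$ and $\nu_2(g)$ are within $O(L^{-1/2})$ of $\mu(g)$. Letting $L\to\infty$ gives $\mu(f|\CT)=0$. Local functions are dense in $L^2(\mu)$, so $\CT$ is trivial.
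\end{proof}

\subsection{An averaging operator}

Recall that $n=\lceil2^9dR/\kappa\rceil$. Define the \emph{grid}
$$\CG=\{x\in\Z^d:\ x_i\bmod n\in\{0,\dots,R-1\}\text{ for some }i\}.$$
Its density is at most
\begin{equation}\label{eq-p}
p:=dR/n\le2^{-9}\kappa .
\end{equation}
Its complement is a union of cubes of side $n-R$, the \emph{cells}, at mutual distances larger than $R$.

Let $E_u$ be the conditional expectation, under $\mu$, given the spins in $\CG+u$. Suppose that $f$ is supported in a finite set $Y$, and let $W$ be the union of the cells of $\CG+u$ which meet $Y$. Then $\gamma_Wf$ is supported in $\CG+u$, so
\begin{equation}\label{eq-Eu}
E_uf=\gamma_Wf .
\end{equation}
Both $W$ and the support of $E_uf$ lie within distance $n-1$ of $Y$. We set
$$A=n^{-d}\sum_{u\in B_n}E_u .$$
This is a self-adjoint operator on $L^2(\mu)$ with $0\le A\le1$. It preserves local functions. It commutes with the shifts, because $\tau_xE_u=E_{u+x}\tau_x$. Our goal is the following estimate.

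\begin{proposition}\label{prop-gap}
On the functions of mean zero, the norm of $A$ is at most $1/2$.
\end{proposition}

We do not yet know that correlations are summable. We therefore work with a class of functions for which they have finite range. Call \emph{current} a finite sum of complex local functions $g$, each satisfying $\gamma_Wg=0$ for some finite set $W$ depending on $g$. Such conditionally centred functions are a classical tool in limit theorems for Gibbs fields, see \cite{CJ}.

If $\gamma_Wg=0$, then $\mu(gf)=0$ for every $f$ supported outside $W$. Thus a current $G$ has mean zero, and for each local $f$ we have $\mu(G\,\tau_xf)=0$ for all but finitely many $x$. By \eqref{eq-Eu}, $f-E_uf$ is a current for every local $f$. It follows that $(1-A)f$ is a current, and that $E_uG=G-(G-E_uG)$ is a current whenever $G$ is one.

\subsection{Linear response for currents}

Fix an integer $M\ge 1$. A family $(G^y)_{y\in\Z^d}$ of local functions is \emph{periodic} if $G^{y+z}=\tau_zG^y$ for all $z\in M\Z^d$. Let $(H^y)$ be a periodic family of real local functions, and write formally $H=\sum_yH^y$. For a current $G$, the sum $\mu(GH):=\sum_y\mu(GH^y)$ has finitely many nonzero terms.

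For each $t$, choose an $M\Z^d$-invariant equilibrium state $\nu_t$ of the periodic interaction $\Phi+tH$. It is preserved by the corresponding Gibbs kernels $\gamma^t_W$.

\begin{lemma}\label{lem-response}
Let $(G^y)$ be a periodic family of currents. As $t\to0$,
\begin{equation}\label{eq-mean}
\nu_t(G^y)=t\,\mu(G^yH)+o(t)\quad\text{uniformly in }y.
\end{equation}
If $L\to\infty$ and $t^2L^d$ stays bounded, then $Z=\sum_{y\in B_L}G^y$ satisfies
\begin{equation}\label{eq-var}
\Var_{\nu_t}Z=\mu(|Z|^2)+o(L^d).
\end{equation}
\end{lemma}

\begin{proof}
We first check that $\nu_t\to\mu$ weakly. A limit point is an $M\Z^d$-invariant Gibbs measure for $\Phi$. The average of its $M^d$ translates is an equilibrium state, hence equals $\mu$. So the limit point has an $M\Z^d$-invariant density with respect to $\mu$. This density is constant because $\mu$ is mixing.

Let $g$ be local with $\gamma_Wg=0$, and let $H_W$ be the sum of the $H^y$ whose support meets $W$. Then, in the sup norm,
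$$\gamma_W^tg=\frac{\gamma_W(ge^{tH_W})}{\gamma_W(e^{tH_W})}=t\,\gamma_W(gH_W)+O(t^2).$$
Moreover $\mu(\gamma_W(gH_W))=\mu(gH)$. Decompose each $G^y$ into such functions $g$, periodically in $y$, and write $g=(g-\gamma_W^tg)+\gamma_W^tg$. We obtain
$$G^y=G^y_t+tN^y+O(t^2),$$
with the following properties. The $G_t^y$ are currents for the kernels $\gamma^t$. They converge uniformly to $G^y$, and their supports and the sets $W$ involved lie within a fixed distance of $y$. The family $(N^y)$ is periodic, does not depend on $t$, and satisfies $\mu(N^y)=\mu(G^yH)$.

Since $\nu_t(G_t^y)=0$ and $\nu_t\to\mu$, we get \eqref{eq-mean}. Uniformity holds because only finitely many $y$ matter modulo $M$.

Under $\nu_t$, the functions $G_t^y$ and $G_t^{y'}$ are uncorrelated once $|y-y'|$ exceeds a fixed constant. Each of the other covariances converges to $\mu(G^y\overline{G^{y'}})$, uniformly by periodicity. Therefore
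$$\Var_{\nu_t}\sum_{y\in B_L}G^y_t=\mu(|Z|^2)+o(L^d),\qquad\mu(|Z|^2)=O(L^d).$$
Next, cut $B_L$ into cubes of side $\ell$, a fixed multiple of $M$, and $O(L^{d-1})$ remaining sites. Periodicity and the triangle inequality give
$$\limsup L^{-2d}\Var_{\nu_t}\sum_{y\in B_L}N^y\le\ell^{-2d}\Var_\mu\sum_{y\in B_\ell}N^y .$$
The right side tends to $0$ as $\ell\to\infty$, by mixing. So $t\sum_{y\in B_L}N^y$ has variance $o(t^2L^{2d})=o(L^d)$. Finally, the terms $O(t^2)$ add up to $O(1)$. This proves \eqref{eq-var}.
\end{proof}

\subsection{Reading a slow mode on the grid}

Let $F$ be a real current. For $k\in\R^d$ we set
$$s(k)=\sum_xe^{ik\cdot x}\mu(F\,\tau_xF),\qquad a(k)=\sum_xe^{ik\cdot x}\mu(F\,\tau_xAF).$$
These are real and even trigonometric polynomials, and $s\ge0$.

\begin{lemma}\label{lem-key}
For every $k$, we have $a(k)\le s(k)/2$.
\end{lemma}

\begin{proof}
By continuity we may assume that $k\in2\pi\mathbb Q^d$ and $2nk\notin2\pi\Z^d$. We write $a=a(k)$ and $s=s(k)$, and we may assume $a>0$. Choose a multiple $M$ of $n$ with $Mk\in2\pi\Z^d$. We apply Lemma \ref{lem-response} with
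$$H^y=\cos(k\cdot y)\,\tau_yF .$$
We let $L\to\infty$, and define $t>0$ by
\begin{equation}\label{eq-t}
t^2aL^d=64 .
\end{equation}
Let $\bar\nu_t$ be the average of the translates of $\nu_t$ by $B_M$. It is shift-invariant, and has the same entropy per site as $\nu_t$.

\smallskip
\emph{The cost of the excitation.} In the variational principle for $\Phi+tH$, the measure $\nu_t$ does at least as well as $\mu$. Since $\mu(H^y)=0$, this means
$$D(\bar\nu_t)\le tM^{-d}\sum_{y\in B_M}\nu_t(H^y).$$
The average of $\cos(k\cdot y)\cos(k\cdot(y+x))$ over $y\in B_M$ is $\frac12\cos(k\cdot x)$. So \eqref{eq-mean} yields
\begin{equation}\label{eq-cost}
D(\bar\nu_t)\le\tfrac12t^2s+o(t^2).
\end{equation}

\smallskip
\emph{An observable carried by the grid.} Set
$$S=\sum_{y\in B_L}e^{ik\cdot y}\tau_yF,\qquad Z=E_0S .$$
The function $Z$ is supported in a subset $X$ of $\CG$ with $|X|\le pL^d+o(L^d)$. We claim that
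\begin{equation}\label{eq-Z}
\mu(|Z|^2)=aL^d+o(L^d).
\end{equation}
Indeed, $F$ is a current, so $\|S\|_2=O(L^{d/2})$. For fixed $u$, the difference $\tau_{-u}S-e^{ik\cdot u}S$ involves $O(L^{d-1})$ translates of $F$, so its norm is $O(L^{(d-1)/2})$. Hence
$$\|E_uS\|_2^2=\|E_0\tau_{-u}S\|_2^2=\|Z\|_2^2+o(L^d).$$
The average of the left side over $u\in B_n$ is $\mu(\bar S\,AS)=aL^d+o(L^d)$. This proves \eqref{eq-Z}.

\smallskip
\emph{Its response.} Put $c(y,w)=\mu\big((E_0\tau_yF)\,\tau_{y+w}F\big)$. This is $n\Z^d$-periodic in $y$, and vanishes for $w$ outside a fixed finite set. For $x\in B_M$,
\begin{align*}
\mu\big((\tau_xZ)H\big)&=\sum_{y\in B_L}\sum_we^{ik\cdot y}\cos\big(k\cdot(x+y+w)\big)\,c(y,w)\\
&=\frac{e^{-ik\cdot x}}2\sum_{y\in B_L}\sum_we^{-ik\cdot w}c(y,w)
+\frac{e^{ik\cdot x}}2\sum_{y\in B_L}e^{2ik\cdot y}\sum_we^{ik\cdot w}c(y,w).
\end{align*}
The first double sum equals $\mu(Z\bar S)+O(L^{d-1})$, and $\mu(Z\bar S)=\mu(|Z|^2)$. The second is $O(L^{d-1})$, because $2nk\notin2\pi\Z^d$.

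Now $\tau_xZ$ is the sum over $y\in B_L$ of the periodic family of currents $e^{ik\cdot y}\tau_xE_0\tau_yF$. Lemma \ref{lem-response} and \eqref{eq-Z} give, for every $x\in B_M$,
\begin{equation}\label{eq-signal}
|\nu_t(\tau_xZ)|=\tfrac12taL^d\,(1+o(1)),\qquad\Var_{\nu_t}(\tau_xZ)=aL^d\,(1+o(1)).
\end{equation}

\smallskip
\emph{The test.} Let $\psi$ be the indicator function of $\{|Z|\ge\frac14taL^d\}$. It is supported in $X$. By \eqref{eq-t}, the square of the threshold is $4aL^d$. Chebyshev's inequality, with \eqref{eq-Z} and \eqref{eq-signal}, gives
$$\mu(\psi)\le\tfrac14+o(1),\qquad\bar\nu_t(\psi)\ge\tfrac34-o(1).$$
We insert this and \eqref{eq-cost} into \eqref{eq-Q}, and let $L\to\infty$. Since $t^2L^d=64/a$, we get
$$\frac\kappa4\le\frac{64\,p\,s}a .$$
By \eqref{eq-p}, this gives $a\le s/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-gap}]
It is enough to consider real functions. Integrating Lemma \ref{lem-key} over $k\in[0,2\pi]^d$ gives
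\begin{equation}\label{eq-half}
\mu(F\,AF)\le\tfrac12\mu(F^2)
\end{equation}
for every real current $F$. In particular this holds for $F=(1-A)f$ with $f$ local. By density, \eqref{eq-half} holds on the closure of the range of $1-A$, which is the orthogonal complement of its kernel.

It remains to identify this kernel. If $Af=f$, then $E_uf=f$ for every $u$, since the $E_u$ are orthogonal projections. Each site lies outside some $\CG+u$. As $\mu$ is quasi-invariant under changes of finitely many spins, $f$ is almost surely invariant under every change of one spin, and hence under every change of finitely many spins. So $f$ agrees almost surely with a $\CT$-measurable function. It is constant by Lemma \ref{lem-tail}. Since $A\ge0$, the proposition follows.
\end{proof}

\subsection{End of the proof}

Let $f$ and $g$ be local, with mean zero and with supports at distance $r$. Set $m=\lfloor r/n\rfloor$. For $j<m$, the function $A^jg$ is supported at distance at least $n$ from the support of $f$. So the set $W$ which computes $E_uA^jg$ in \eqref{eq-Eu} avoids the support of $f$, and $\mu(f\,A^{j+1}g)=\mu(f\,A^jg)$. Therefore
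$$|\mu(fg)|=|\mu(f\,A^mg)|\le2^{-m}\|f\|_2\|g\|_2 .$$
A function of $L^2(\mu)$ supported in an infinite set is a limit of local functions supported in that set. This proves (1).

Proposition \ref{prop-gap} also gives
$$\tfrac12\Var_\mu f\le n^{-d}\sum_{u\in B_n}\mu\big(|f-E_uf|^2\big).$$
Given the spins of $\CG+u$, the cells are independent. The law of a cell gives each of its finitely many configurations a probability bounded from below, uniformly in the conditioning. So it satisfies the inequality of (2) with a uniform constant. This inequality passes to products with the same constant, and (2) follows. \qed

\section{Proof of Theorem \ref{thm-main}}\label{sec-main}

Theorem \ref{thm-main} follows from Theorem \ref{thm-quad}, with $\kappa=\eps/8$, and from the next proposition. It is a quantitative form of Israel's construction \cite{Is75}, \cite[Chapter V]{Is}.

\begin{proposition}\label{prop-israel}
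Let $\mu$ be an equilibrium state for $\Phi\in\CB$. If $\psi:\Sigma\to[0,1]$ is supported in a nonempty finite set $X$, then $\delta(\Phi)\le8|X|\,\beta_c(\psi)$.
\end{proposition}

We use Ekeland's principle \cite{Ek} in the following form. Let $U\ge0$ be a continuous function on a Banach space, and let $\lambda>0$. Then there is a point $J$ with $\lambda\|J\|\le U(0)$ such that $U(J')\ge U(J)-\lambda\|J'-J\|$ for all $J'$.

\begin{proof}
Let $\nu$ be invariant, with $b:=\nu(\psi)-\mu(\psi)\ne0$, and let $\rho=(\mu+\nu)/2$. For $J=(J_*,(J_x)_{x\in\Z^d})$ in $\ell^1$, set
$$\Phi^J=\Phi+J_*[\psi]+\sum_xJ_x[\psi\,\tau_x\psi],\qquad U(J)=\CP(\Phi^J)-h_\rho-\rho(\varphi_{\Phi^J}).$$
Then $\|\Phi^J-\Phi\|\le2|X|\,\|J\|_1$. The function $U$ is continuous and nonnegative, and $U(0)=D(\nu)/2$. Let $J$ be given by Ekeland's principle with $\lambda=b^2/16$. We have
\begin{equation}\label{eq-dist}
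\|\Phi^J-\Phi\|\le16|X|\,D(\nu)/b^2 .
\end{equation}

We claim that $\Phi^J\in\CC$. Suppose instead that it has a unique equilibrium state $\rho'$. By Fact (b), $U$ has partial derivatives at $J$. They are at most $\lambda$ in absolute value, that is,
$$|\rho'(\psi)-\rho(\psi)|\le\lambda,\qquad|\rho'(\psi\,\tau_x\psi)-\rho(\psi\,\tau_x\psi)|\le\lambda\quad\text{for all }x .$$
Hence the variances of $L^{-d}\sum_{x\in B_L}\tau_x\psi$ under $\rho$ and under $\rho'$ differ by at most $3\lambda$. The first is at least $b^2/4=4\lambda$, since $\rho$ is an equal mixture of two measures whose means differ by $b$. The second tends to $0$, since $\rho'$ is ergodic. This contradiction proves the claim.

So $\delta(\Phi)$ is at most the right side of \eqref{eq-dist}. It remains to take the infimum over $\nu$.
\end{proof}

\section{Proof of Theorem \ref{thm-smooth}}\label{sec-smooth}

We work in a ball of parameters on which $\delta(\Phi(t))\ge\eps$, for some $0<\eps\le1$. The interactions have a common range, so $\kappa$ and $n$ can be chosen independently of $t$. We write $\mu_t$, $D_t$ and $A_t$ for the objects attached to $\Phi(t)$. Constants are uniform over the ball.

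\subsection{Comparison of nearby states}

From the definition of the deficit,
$$D_t(\mu_{t'})+D_{t'}(\mu_t)=\sum_{i=1}^q(t'_i-t_i)\big(\mu_{t'}(\varphi_{\Phi^i})-\mu_t(\varphi_{\Phi^i})\big).$$
The functions $\varphi_{\Phi^i}$ are local. By \eqref{eq-Q}, the right side is at most $C|t'-t|\,D_t(\mu_{t'})^{1/2}$. Thus $D_t(\mu_{t'})\le C|t'-t|^2$. Using \eqref{eq-Q} again, we obtain
\begin{equation}\label{eq-lip}
|\mu_{t'}(\Omega)-\mu_t(\Omega)|\le C|X|^{1/2}\,|t'-t|
\end{equation}
for every event $\Omega$ supported in $X$.

\subsection{Finite differences}

Fix a local function $f$, and set
$$v(t)=\mu_t(f),\qquad v_m(t,\omega)=A_t^mf(\omega).$$
The function $v$ is continuous by \eqref{eq-lip}. All the functions $v_m(t,\cdot)$ are supported in one cube of side $Cm$. By Proposition \ref{prop-gap} and Chebyshev's inequality, the event
$$\Omega_t=\{\omega:\ |v_m(t,\omega)-v(t)|>2^{-m/2}\}$$
satisfies $\mu_t(\Omega_t)\le C2^{-m}$.

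By \eqref{eq-Eu}, $A_t^mf$ is an average of compositions of $m$ Gibbs kernels applied to $f$. Their volumes can be chosen independently of $t$, with at most $Cm^d$ sites. The derivatives of order $j$ in $t$ of such a kernel have norm at most $C_jm^{dj}$ on bounded functions. By Leibniz's rule, the derivatives of order $j$ of $v_m(\cdot,\omega)$ are bounded by $C_jm^{(d+1)j}$, uniformly in $\omega$.

Fix $j\ge1$. For small $z\in\R^q\setminus\{0\}$, take $m=\lceil2j\log_2(1/|z|)\rceil$. By \eqref{eq-lip},
$$\sum_{i=0}^j\mu_t(\Omega_{t+iz})\le C_j\big(2^{-m}+m^{d/2}|z|\big)<1 .$$
So some configuration $\omega$ lies outside all these events. Comparing $v$ with the smooth function $v_m(\cdot,\omega)$ at the points $t+iz$, we get
$$\Big|\sum_{i=0}^j(-1)^i\binom ji v(t+iz)\Big|\le C_j\big(2^{-m/2}+m^{(d+1)j}|z|^j\big)\le C'_j|z|^{j-1/2}.$$
A continuous function whose differences of order $j$ are locally uniformly $O(|z|^{j-1/2})$ is of class $C^{j-1}$. This is the classical description of H\"older spaces by differences, see \cite{Tr}. As $j$ is arbitrary, $v$ is $C^\infty$.

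By Fact (b), the partial derivatives of $t\mapsto\CP(\Phi(t))$ are the functions $\mu_t(\varphi_{\Phi^i})$. So the pressure is $C^\infty$ as well. \qed

\section{Proof of Theorem \ref{thm-conv}}\label{sec-conv}

Call \emph{packing} a finite family of weights $p_X>0$, indexed by nonempty finite sets, such that $\sum_{X\ni x}p_X\le1$ for every site $x$. For a probability $\pi$ on finitely many spins, let $K(\pi)$ be the best constant in
\begin{equation}\label{eq-shearer}
\Var_\pi\sum_Xf_X\le K(\pi)\sum_X\frac{\Var_\pi f_X}{p_X},
\end{equation}
over all packings and all real functions $f_X$ supported in $X$. Write $\pi(f|X)$ for the conditional expectation given the spins in $X$. By Hilbert space duality, $K(\pi)$ is also the best constant in
\begin{equation}\label{eq-dual}
\sum_Xp_X\Var_\pi\pi(f|X)\le K(\pi)\Var_\pi f .
\end{equation}
We first bound this constant for $\Phi$. We then show that the bound survives small perturbations in $\CB$.

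\subsection{From the spectral gap to packings}

\begin{lemma}\label{lem-shearer}
Under \eqref{eq-unifgap}, there is $K_0$ such that $K(\gamma_W(\cdot|\eta))\le K_0$ for all finite $W$ and all $\eta$.
\end{lemma}

\begin{proof}
Let $\pi=\gamma_W(\cdot|\eta)$. Constants below depend only on $d$, $R$ and $C_0$. The operators $Q_x=1-\gamma_{\{x\}}$, $x\in W$, are orthogonal projections in $L^2(\pi)$. If $|x-y|>R$ they commute, so that $Q_xQ_y\ge0$. Let $T_t=\exp(-t\sum_xQ_x)$.

Let $f$ be supported in $X$, with $\Var_\pi f=1$. Put $u_x(t)=\|Q_xT_tf\|_2^2$ and $u(t)=\sum_xu_x(t)$. The spectral theorem and \eqref{eq-unifgap} give
$$2\int_0^\infty u(t)\,dt=1,\qquad u(t)\le e^{-t/C_0}\quad\text{for }t\ge1 .$$
Moreover,
$$u_x'=-2\sum_y\langle Q_xT_tf,Q_yT_tf\rangle\le\sum_{|y-x|\le R}(u_x+u_y).$$
The function $w=\sum_{x\notin X}e^{\dist(x,X)}u_x$ therefore satisfies $w(0)=0$ and $w'\le C(w+u)$. Hence $w(t)\le Ce^{Ct}$. For $0<\alpha<1$, H\"older's inequality gives
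$$\sum_xe^{\alpha\dist(x,X)}u_x\le u+w^\alpha u^{1-\alpha}.$$
The right side is at most $2u+w$. If $\alpha$ is small enough, it also decays exponentially for $t\ge1$. Fixing such an $\alpha$, we obtain for every $f$ supported in $X$
\begin{equation}\label{eq-weighted}
\int_0^\infty\sum_xe^{\alpha\dist(x,X)}\|Q_xT_tf\|_2^2\,dt\le C\Var_\pi f .
\end{equation}

For a packing, $\sum_Xp_Xe^{-\alpha\dist(x,X)}\le\sum_ye^{-\alpha|x-y|}\le C$. The Cauchy--Schwarz inequality then gives
\begin{align*}
\Var_\pi\sum_Xf_X&=2\int_0^\infty\sum_x\Big\|\sum_XQ_xT_tf_X\Big\|_2^2dt\\
&\le C\sum_X\frac1{p_X}\int_0^\infty\sum_xe^{\alpha\dist(x,X)}\|Q_xT_tf_X\|_2^2\,dt .
\end{align*}
We conclude with \eqref{eq-weighted}.
\end{proof}

\subsection{Removing a perturbation by revealing spins}

The next argument is a localization scheme in the sense of Chen and Eldan \cite{CE}, closed by a self-consistent bound as in \cite{AKV}.

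Let $\Psi\in\CB$ and set $\theta=2\|\Psi\|$. Fix a cube $B$. For $Y\subset B$, put $U_Y=\Psi_Y+\|\Psi_Y\|_\infty$. Then $U_Y\ge0$ and $\sum_{Y\ni x}\|U_Y\|_\infty\le\theta$ for all $x$. For $0\le s\le1$, let $\CM_s$ be the set of probabilities proportional to
$$\exp\Big(s\sum_{Y\subset B}U_Y\Big)\,\gamma_W(\cdot|\eta),\qquad W\subset B,\ \eta\in\Sigma .$$
Seen on $\Lambda^B$, this is a finite set. Let $K_s^*$ be the largest value of $K(\pi)$ on $\CM_s$. By \eqref{eq-dual}, it is a lower semicontinuous function of $s$, bounded by $|B|$. By Lemma \ref{lem-shearer}, $K_0^*\le K_0$.

\begin{lemma}\label{lem-trickle}
If $\theta K_0\le1/2$, then $K_1^*\le2K_0$.
\end{lemma}

\begin{proof}
Let $\pi\in\CM_s$ and let $\omega$ have law $\pi$. Given $\omega$, attach to the sets $Y\subset B$ independent Poisson clocks with rates $U_Y(\omega)$. When the clock of $Y$ rings, reveal $Y$ and the spins of $\omega$ in $Y$. Let $\pi_t$ be the conditional law of $\omega$ given what has been revealed up to time $t\le s$.

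The likelihood of the observed rings is $\exp(-t\sum_YU_Y(\omega))$ times one factor $U_Y(\omega)$ for each ring. These last factors depend only on revealed spins. By Bayes' formula, $\pi_t\in\CM_{s-t}$.

For a real function $f$, the process $\pi_t(f)$ is a martingale of finite variation. For each $Y$ and each $\zeta\in\Lambda^Y$, it jumps to $\pi_t(f|\omega_Y=\zeta)$ at rate $U_Y(\zeta)\,\pi_t(\omega_Y=\zeta)$. Hence $V(t)=\E\Var_{\pi_t}f=\pi(f^2)-\E[\pi_t(f)^2]$ satisfies
\begin{align*}
-V'(t)&=\E\sum_Y\pi_t\Big(U_Y\big(\pi_t(f|Y)-\pi_t(f)\big)^2\Big)\\
&\le\E\sum_Y\|U_Y\|_\infty\Var_{\pi_t}\pi_t(f|Y)\ \le\ \theta K^*_{s-t}V(t),
\end{align*}
by \eqref{eq-dual}. With $I(s)=\int_0^sK_t^*\,dt$, we get $\Var_\pi f\le e^{\theta I(s)}\,\E\Var_{\pi_s}f$.

Take $f=\sum_Xf_X$ and apply \eqref{eq-shearer} to $\pi_s\in\CM_0$. Since $\E\Var_{\pi_s}f_X\le\Var_\pi f_X$, we obtain
$$K_s^*\le K_0\,e^{\theta I(s)} .$$
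This says that $(e^{-\theta I})'\ge-\theta K_0$ almost everywhere. So $e^{-\theta I(1)}\ge1/2$, and $K_1^*\le2K_0$.
\end{proof}

\subsection{Differentiability of the pressure}

Let $\|\Psi\|<1/(4K_0)$, and let $\psi$ be a real function supported in a finite set $X$. For small $|t|$, Lemma \ref{lem-trickle} applies to $\Psi+t[\psi]$.

Consider the pressure of $\Phi+\Psi+t[\psi]$ in the cube $B$, with a fixed boundary condition for $\Phi$ and free boundary condition for the perturbation. Its second derivative in $t$ is
$$\frac1{|B|}\Var_\pi\sum_{x:\,X+x\subset B}\tau_x\psi ,$$
where $\pi$ is the corresponding finite-volume measure. The weights $1/|X|$ on the sets $X+x\subset B$ form a packing. So this derivative lies between $0$ and $2K_0|X|\,\|\psi\|_\infty^2$, for every $B$.

Letting $B$ grow, we find that $t\mapsto\CP(\Phi+\Psi+t[\psi])$ is $C^1$ near $0$. By Fact (b), $\Phi+\Psi$ has a unique equilibrium state. Hence $\delta(\Phi)\ge1/(4K_0)$. \qed

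\end{document}
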